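# Tight Bounds for Non-Adaptive Convexity Testing

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many membership queries are needed to decide whether a set $S\subseteq\mathbb R^n$ is convex or $\varepsilon$-far from convex under the standard Gaussian distribution. For non-adaptive testers, the best bounds in the literature are $n^{1/4-c}$ from below and $2^{\tilde O(\sqrt n)}$ from above. We show that the answer is cubic in the dimension:

- For every $c>0$ there is a constant $\varepsilon>0$ for which every non-adaptive tester needs $\Omega(n^{3-c})$ queries.
- There is a non-adaptive tester that makes $n^3\cdot\mathrm{poly}(\log n,1/\varepsilon)$ queries.

We also give an adaptive tester with $n^{5/2+c}\cdot\mathrm{poly}(1/\varepsilon)$ queries. Adaptivity therefore saves a polynomial factor in convexity testing, which it cannot do in Boolean monotonicity testing.

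## 1 Introduction

Efficient algorithms for optimizing over a high-dimensional set, sampling from it, or measuring it usually assume that the set is convex. Property testing asks what it costs to check this assumption:

> How many membership queries are needed to tell a convex subset of $\mathbb R^n$ from a set that is far from every convex set?

We measure distance with the standard Gaussian distribution. Building on the learning algorithm of [KOS08], Chen, Freilich, Servedio and Sun [CFSS17] gave a tester that uses $2^{\tilde O(\sqrt n)/\varepsilon^2}$ random samples. Chen, De, Nadimpalli, Servedio and Waingarten [CDNSW24] proved the first dimension-dependent lower bounds for testers that choose their queries. In particular, they showed that non-adaptive testers need $n^{1/4-c}$ queries. This leaves an exponential gap.

Their work is guided by an analogy with monotone Boolean functions. For monotonicity the exponent is known: $\tilde O(\sqrt n)$ non-adaptive queries suffice [KMS18], and $n^{1/2-c}$ queries are necessary even with adaptivity [CCCPS25]. We determine the non-adaptive exponent for convexity, and we show that the analogy fails for adaptivity.

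### 1.1 Our Results and Discussion

All testers in this paper may make two-sided errors.

**Theorem 1 (Non-adaptive lower bound).** *For every constant $c>0$ there is a constant $\varepsilon>0$ such that every non-adaptive $\varepsilon$-tester for convexity over $N(0,I_n)$ makes $\Omega(n^{3-c})$ queries.*

**Theorem 2 (Non-adaptive upper bound).** *There is a non-adaptive $\varepsilon$-tester for convexity over $N(0,I_n)$ that makes $n^3\cdot\mathrm{poly}(\log n,1/\varepsilon)$ queries.*

So the exponent of $n$ for non-adaptive convexity testing is exactly $3$. Adaptive testers do better.

**Theorem 3 (Adaptive upper bound).** *For every constant $c>0$ there is an adaptive $\varepsilon$-tester for convexity over $N(0,I_n)$ that makes $O_c(n^{5/2+c})\cdot\mathrm{poly}(1/\varepsilon)$ queries.*

We do not determine the adaptive exponent, and we have not optimized the dependence on $\varepsilon$.

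### 1.2 Techniques

The exponent $3$ comes from the following picture. Describe the boundary of a set as the graph of a function with fluctuations of constant size. The function may be pieced together from cells of width $n^{1/4}$, each with its own Hessian. Eigenvalues of order $-1/\sqrt n$ can already make the set far from convex. Across one cell, the unknown part of such a Hessian changes the function by only $n^{-1/2}$. If the function also carries noise of constant size, each query reveals about $1/n$ bits about a matrix with $n^2$ entries.

#### 1.2.1 The Nazarov Cascade

The noise must be convex, and a tester must not be able to avoid it by placing its queries close together. Nazarov's body [Naz03], an intersection of many random halfspaces, provides convex noise at one scale. We nest a constant number of such constructions at geometrically decreasing scales, and call the result the *Nazarov cascade*.

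#### 1.2.2 Non-Adaptive Lower Bound

Each top-level cell of the cascade receives an independent random quadratic form. The form is positive semidefinite in the yes case and has many negative eigenvalues in the no case. We show that any $q$ fixed queries can be simulated by Gaussian measurements of these forms with total signal-to-noise ratio about $q/n$. Moment matching shows that the two cases cannot be distinguished until this total is nearly $n^2$.

#### 1.2.3 Non-Adaptive Upper Bound

The tester smooths a gauge function of the set and estimates its Hessian at random points. Soundness rests on a dimension-free inequality, which bounds the distance from a function to the convex functions by the negative part of its Hessian. A single smoothing scale does not suffice, because the gauge can be large on much of the space. We smooth more where the gauge is larger, and combine the scales by taking a maximum.

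#### 1.2.4 Adaptive Upper Bound

An adaptive tester need not estimate the whole Hessian. It runs stochastic gradient descent twice and watches the inner product of the two trajectories. Negative curvature makes this inner product grow. As long as it stays small, the nonlinear terms can be controlled, even though the iterates have length nearly $n^{1/4}$.

### 1.3 Related Work

Rademacher and Vempala [RV04] introduced high-dimensional convexity testing, with a relative notion of distance. Exponential lower bounds for particular testers appear there and in [BB20]. Black, Blais and Harms [BBH24] study the ternary cube, and [FMMN25] studies Lipschitz convex functions given by samples.

Our lower bound takes two ideas from [CDNSW24]. One is to hide independent data behind the facets of a Nazarov body. The other, which they adapt from [CDST15], is to use quadratic forms with matching moments. One level of our cascade is Smith's max-stable process [Smi90, KSH09]. The nesting resembles Ruelle's cascades [Rue87] and the multilevel Talagrand functions of [CWX17, CCCPS25]. The second-moment method for linear measurements of a matrix follows Li and Woodruff [LW16].

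Our Hessian inequality is a second-order counterpart of the directed Poincaré inequality that Ferreira Pinto [Fer24] proved by optimal transport. Its proof uses a regularity estimate of Kolesnikov [Kol10], the transport description of convex order [WZ23], and an equation modelled on moment measures and their Stein kernels [CK15, Fat19]. Needell, Swartworth and Woodruff [NSW22] used stochastic gradient descent to test positive semidefiniteness from exact linear measurements.

## 2 Preliminaries

### 2.1 Gaussian Random Variables

We write $\gamma$ for the standard Gaussian measure and $Z$ for a vector with law $\gamma$. Let $P_t\varphi(x)=\mathbb E\,\varphi(x+\sqrt tZ)$, and let $\|Y\|_r$ be the $L^r$ norm of a random variable. For a symmetric matrix $A$, let $\mathrm{neg}(A)$ be the Frobenius norm of its negative part. This is the distance from $A$ to the positive semidefinite cone. Hence $\mathrm{neg}$ is convex, $1$-Lipschitz, and non-increasing in the semidefinite order. We have

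$$\nabla^2P_t\varphi(x)=\tfrac1t\,\mathbb E[\varphi(x+\sqrt tZ)(ZZ^T-I)],\qquad \|\mathbb E[Y(ZZ^T-I)]\|_F\le\sqrt2\,\|Y\|_2. \tag{1}$$

The inequality follows from Cauchy–Schwarz and $\mathrm{Var}(Z^TAZ)=2\|A\|_F^2$.

We use the following standard facts.

- *Concentration.* An $L$-Lipschitz function of $Z$ exceeds its mean or median by $r$ with probability at most $e^{-r^2/2L^2}$. The $r$-neighborhood of a set of measure at least $1/2$ has measure at least $1-e^{-r^2/2}$.
- *Hypercontractivity.* A polynomial $Y$ of degree $d$ in $Z$ satisfies $\|Y\|_r\le r^{d/2}\|Y\|_2$ for $r\ge2$.

A random vector $y$ is *$\Sigma$-subgaussian* if $\mathbb Ee^{v\cdot y}\le e^{v^T\Sigma v/2}$ for all $v$.

**Fact 2.1.** *Let $y,y'$ be independent, $\alpha\Sigma$-subgaussian and $\alpha'\Sigma$-subgaussian respectively. Then $\|y\cdot y'\|_r=O(r\sqrt{\alpha\alpha'}\,\|\Sigma\|_F)$ for $r\geq 1$.*

*Proof.* If $\lambda^2\alpha\alpha'\|\Sigma\|_F^2\le1/2$, then
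$$\mathbb Ee^{\lambda y\cdot y'}\le\mathbb Ee^{\lambda\sqrt\alpha\,y'\cdot\Sigma^{1/2}Z}\le\mathbb Ee^{\lambda^2\alpha\alpha'|\Sigma Z|^2/2}\le e^{\lambda^2\alpha\alpha'\|\Sigma\|_F^2}.\qquad\square$$

### 2.2 Poisson Processes

An *exponential process of weight $\omega$* is a Poisson process on $\mathbb R$ with intensity $\omega e^{-s}ds$. The expected number of its points above $s$ is $\omega e^{-s}$. Its maximum is $\ln\omega$ plus a Gumbel variable. The Gumbel law has distribution function $\exp(-e^{-s})$, density at most $1$, and a finite moment generating function on $(-\infty,1)$. Adding i.i.d. marks $Y$ to the points gives an exponential process of weight $\omega\,\mathbb Ee^Y$.

We also use the Mecke formula [LP17]. It computes the expectation of a sum over the points of a Poisson process by adjoining one extra point to the process and integrating against the intensity.

### 2.3 Property Testing

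All sets are measurable. A set $S$ is *$\varepsilon$-far from convex* if $\gamma(S\triangle K)\ge\varepsilon$ for every convex $K$. An *$\varepsilon$-tester* accepts each convex set, and rejects each $\varepsilon$-far set, with probability at least $2/3$. It is *non-adaptive* if it chooses all its queries before seeing any answer.

## 3 The Nazarov Cascade

In Sections 3 and 4, $c\in(0,1)$ is fixed, $n$ is large, and implied constants may depend on $c$. *Negligible* means $n^{-\omega(1)}$. Set

$$\theta=c/40,\qquad \rho_k=n^{1/4-(k-1)\theta},\qquad a_k=\rho_k^2/\sqrt n,\qquad \Delta=(\ln n)^{2/3}.$$

Thus $a_1=1$. Let $D$ be the least integer with $\rho_D\le n^{-3}$. It is a constant.

**Definition 3.1 (Nazarov cascade).** The cascade is a random rooted tree of depth $D$. The children of each non-leaf node are the points $(G,g)\in\mathbb R\times\mathbb R^n$ of an independent Poisson process with intensity $e^{-G}dG\,\gamma(dg)$. A node $w=(G,g)$ at depth $k\ge1$ has *score*
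$$\sigma_w(x)=G+\frac{g\cdot x}{\rho_k}-\frac{|x|^2}{2\rho_k^2}.$$
Put $V_w=0$ for leaves. For a node $v$ at depth $k-1\ge1$, put $V_v=\sup_w(a_k\sigma_w+V_w)$, where $w$ ranges over the children of $v$.

Note that $a_k\sigma_w(x)+|x|^2/(2\sqrt n)$ is affine at every depth.

### 3.1 Useful Estimates

**Lemma 3.2.** *For any $y$, replacing $x$ by $x-y$ in the scores of the children of a node does not change the law of this family of functions. In particular, their values at a fixed point form an exponential process of weight $1$.*

*Proof.* Write $\rho=\rho_k$. We have
$$\sigma_w(x)=\sigma_w(y)+(g-y/\rho)\cdot(x-y)/\rho-|x-y|^2/(2\rho^2).$$
The map $(G,g)\mapsto(\sigma_w(y),\,g-y/\rho)$ preserves Lebesgue measure and the function $G+|g|^2/2$. So it preserves the intensity. $\square$

**Lemma 3.3.** *For $v$ at depth $k\ge1$ and any $x$, we have $\mathbb Ee^{\lambda V_v(x)/a_k}=1+o(1)$, uniformly in $|\lambda|\le\ln n$.*

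*Proof.* This is trivial for $k=D$. If it holds at depth $k+1$, then $V_v(x)/a_{k+1}$ is a Gumbel variable shifted by $o(1)$. The variable $V_v(x)/a_k$ is $n^{-2\theta}$ times this. $\square$

The next lemma says that a node scores well only on nearby points.

**Lemma 3.4.** *Consider a random countable family of functions, each equal to an affine function minus $|x|^2/(2\rho^2)$. Suppose their values at any fixed point form an exponential process of weight at most $1$. If $|x-y|>\rho\ln n$, then the probability that some member is at least $-\Delta$ at both $x$ and $y$ is negligible.*

*Proof.* Such a member is at least $-\Delta+(\ln n)^2/8$ at $(x+y)/2$. The expected number of these is at most $e^{\Delta-(\ln n)^2/8}$. $\square$

**Lemma 3.5.** *Give the points $s$ of an exponential process of weight in $[1/2,1]$ i.i.d. marks $Y$. Suppose $\mathbb Ee^Y\ge1/2$ and $\mathbb Ee^{\lambda Y}\le2e^{C\lambda^2}$ for $0\le\lambda\le\ln n$, where $C\geq1$ is a constant. Except with negligible probability, the point maximizing $s+Y$ has $s\ge-\Delta$.*

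*Proof.* The maximum is below $-\Delta/2$ with probability at most $\exp(-e^{\Delta/2}/4)$. Take $\lambda=\Delta/(4C)$. The expected number of points with $s<-\Delta$ and $s+Y\ge-\Delta/2$ is at most
$$\int_{-\infty}^{-\Delta}e^{-s}\cdot2e^{C\lambda^2+\lambda(s+\Delta/2)}ds\le2e^{\Delta-\Delta^2/(16C)}.$$
Both bounds are negligible. $\square$

## 4 Non-Adaptive Lower Bound

We prove Theorem 1 in dimension $n+1$.

### 4.1 The $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ Distributions

Let $\ell=\lceil120/c\rceil$ and $\Lambda=4(D+6)$. Let $b$ be binomial with parameters $\ell+1$ and $1/2$. Define $s=\Lambda(b-1)$, conditioning on $b$ being odd in the yes case and even in the no case.

In the yes case $s\ge0$, and in the no case $\Pr[s=-\Lambda]=2^{-\ell}$. The first $\ell$ moments of $s$ agree in the two cases, because a finite difference of order $\ell+1$ annihilates polynomials of degree at most $\ell$.

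Let $m=\lfloor n/16\rfloor$. Take independent copies $s_1,\dots,s_m$ of $s$ and independent vectors $u_1,\dots,u_m\sim\gamma$. Let $X$ be an independent standard Gaussian symmetric matrix, so $\langle X,A\rangle\sim N(0,\|A\|_F^2)$ for symmetric $A$. Define

$$N=X+\frac1{\sqrt n}\sum_{j=1}^ms_j(u_ju_j^T-I),\qquad \mu=3+\frac mn\mathbb Es,\qquad Q=\frac{\mu}{\sqrt n}I+\frac Nn,\qquad \phi(x)=\frac{x^TNx}n.$$

**Lemma 4.1.** *Let $\alpha=2^{-\ell}/32$.*

*(a) Except with negligible probability, the following hold. We have $\|N\|_{\rm op}=O(\sqrt n)$ and $|\mathrm{tr}\,N|\le n$. In the yes case $Q\succeq0$. In the no case $Q\preceq-(D/\sqrt n)I$ on a subspace of dimension $\lceil\alpha n\rceil$.*

*(b) If $|x|\le2\sqrt n$, then $\mathbb E\phi(x)=0$ and $\mathbb Ee^{\lambda\phi(x)}\le e^{O(\lambda^2)}$ for $0\le\lambda\le\ln n$.*

*Proof.* By standard tail bounds [Ver18], all of the following hold except with negligible probability:

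- $\|X\|_{\rm op}\le2\sqrt n$ and $|\mathrm{tr}\,N|\le n$;
- the singular values of $(u_1,\dots,u_m)$ lie in $[\sqrt n/2,2\sqrt n]$;
- $|\sum_j(s_j-\mathbb Es)|\le n$;
- in the no case, at least $\alpha n$ of the $s_j$ equal $-\Lambda$.

Then $\|N\|_{\rm op}=O(\sqrt n)$, and $\sqrt n\,Q=Q_0+\frac1n\sum_js_ju_ju_j^T$ with $0\preceq Q_0\preceq6I$. This settles the yes case. In the no case, consider the vectors $v\in\mathrm{span}(u_j)$ orthogonal to every $u_j$ with $s_j\ne-\Lambda$. They form a space of dimension at least $\alpha n$, on which $\sqrt n\,v^TQv\le(6-\Lambda/4)|v|^2=-D|v|^2$.

For (b), $\phi(x)$ is distributed as $(|x|^2/n)\big(z_0+n^{-1/2}\sum_js_j(z_j^2-1)\big)$, with independent standard normal $z_j$. The $s_j$ are bounded, so the chi-squared moment generating function gives the claim. $\square$

Draw a cascade, and give each depth-one node $i$ an independent copy $(N_i,Q_i,\phi_i)$. Define

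$$h(x)=\sup_i\big(\sigma_i(x)+\phi_i(x)+V_i(x)\big),\qquad f(x)=h(x)+\Big(\frac D2+\mu\Big)\frac{|x|^2-n}{\sqrt n},$$
$$S=\{(x,z)\in\mathbb R^{n+1}:\ |x|\le2\sqrt n,\ z\ge f(x)\}.$$

The distribution $\mathcal D_{\rm no}$ is the law of $S$ in the no case. The distribution $\mathcal D_{\rm yes}$ is its law in the yes case, after deleting every node $i$ with $Q_i\not\succeq0$.

Before any deletion, $h(x)$ is a Gumbel variable shifted by $O(1)$ for each fixed $|x|\le2\sqrt n$. This follows from Lemmas 3.3 and 4.1(b).

### 4.2 Distance to Convexity

The function $f$ is a supremum, over leaves, of functions of the form $x^TQ_ix$ plus an affine function. So every set drawn from $\mathcal D_{\rm yes}$ is convex.

**Lemma 4.2.** *There is a constant $\varepsilon_0>0$ such that $S\sim\mathcal D_{\rm no}$ is $\varepsilon_0$-far from convex with probability at least $\varepsilon_0$.*

*Proof.* For each node $i$ satisfying Lemma 4.1(a), let $E_i$ be the orthogonal projection onto the subspace given there. Draw $x\sim\gamma$ and $v\sim N(0,E_i/\sqrt n)$ independently. Both $x+v$ and $x-v$ have law $N(0,I+E_i/\sqrt n)$. Let $r_i$ be its density with respect to $\gamma$.

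For a constant $R\ge1$, call $(i,x,v)$ *violating* if:

- at each $y\in\{x,x+v,x-v\}$, node $i$ is the unique maximizer in $h(y)$, and $|y|\le2\sqrt n$ and $|f(y)|\le R$;
- $r_i(x+v)\le R$ and $r_i(x-v)\le R$;
- $f(x+v)+f(x-v)-2f(x)\le-\alpha$.

Let $\mathfrak m$ be the sum over $i$ of the law of $(x,v)$ restricted to violating triples. Since the maximizer is unique, $\mathfrak m$ has mass at most $1$. For the same reason, its images under $x$, $x+v$ and $x-v$ are each at most $R\gamma$.

We first show that its expected mass is $\Omega(1)$. By the Mecke formula and Lemma 3.2, the expected mass equals $\int e^{-G}\Pr[(i,x,v)\text{ is violating}]\,dG$. Here $i$ is an extra node, adjoined to an independent cascade, with score
$$\sigma_i(y)=G+g\cdot(y-x)/\rho_1-|y-x|^2/(2\rho_1^2).$$
At the three points $y$, the following quantities do not depend on $G$ and are bounded in probability:

- $\sigma_i(y)-G$, because $\mathbb E|v|^2\le\rho_1^2$;
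- $\phi_i(y)$ and $(|y|^2-n)/\sqrt n$, whose means and variances given $N_i$ are $O(1)$ by Lemma 4.1(a);
- $r_i(x\pm v)$, whose mean is $(1-1/n)^{-\lceil\alpha n\rceil/2}$;
- $V_i(y)$, which tends to $0$ in probability;
- the supremum over the other nodes, which is a Gumbel variable shifted by $O(1)$.

With probability $1-o(1)$ we also have $|v|^2/\sqrt n\ge\alpha/2$. If node $i$ is the maximizer at all three points, the second difference of $f$ is then
$$2v^TQ_iv+(D-1)|v|^2/\sqrt n+o(1)\le-(D+1)\alpha/2+o(1)\le-\alpha.$$
So there are constants $G_0$ and $R$ such that, for every $G\in[G_0,G_0+1]$, the triple is violating with probability at least $1/2$. Hence the expected mass is $\Omega(1)$. Since the mass is at most $1$, it is $\Omega(1)$ with probability $\Omega(1)$.

Fix such an outcome and a convex set $K$. For $(x,v)$ drawn from $\mathfrak m$ and $t$ uniform in $[0,\alpha/4]$, the two points $(x\pm v,\,f(x\pm v)+t)$ lie in $S$, and their midpoint does not. So one of these three points lies in $S\triangle K$. Each has last coordinate in $[-R,R+1]$, and its law is at most $4R/\alpha$ times the product of $\gamma$ and Lebesgue measure. Each law is therefore at most a constant times the Gaussian measure on $\mathbb R^{n+1}$. It follows that $S\triangle K$ has measure $\Omega(1)$. $\square$

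### 4.3 Proof of Theorem 1

We use two kinds of *measurement* of $N$, each specified by a symmetric matrix $A$. An *exact* measurement returns $\langle N,A\rangle$ and has cost $1$. A *noisy* measurement returns $\langle N,A\rangle+\zeta$, with a fresh standard normal $\zeta$, and has cost $\|A\|_F^2$.

**Lemma 4.3.** *For a fixed list of measurements of total cost at most $n^{2-c/2}$, the laws of the outcomes in the yes and no cases are within total variation distance $n^{-5}$.*

**Lemma 4.4.** *Fix $q\le n^{3-c}$ queries. The set $S$ can be generated together with a random variable $\mathfrak F$ that is independent of the matrices $N_i$ and has the same law in both cases, so that the following holds with probability $1-o(1)$. The variable $\mathfrak F$ specifies at most $n^3$ depth-one nodes $i$ and, for each, a list of measurements of $N_i$ of total cost at most $n^{2-c/2}$. The answers to the queries equal a fixed function of $\mathfrak F$ and the outcomes of these measurements.*

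*Proof of Theorem 1.* Given $\mathfrak F$, the measurements of different matrices are independent. By the two lemmas, the answers to any $n^{3-c}$ fixed queries under $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ are within total variation distance $o(1)+n^3\cdot n^{-5}=o(1)$.

A constant number of repetitions reduces the error of an $\varepsilon_0$-tester to $\varepsilon_0/4$. By Lemma 4.2, its acceptance probabilities under the two distributions then differ by at least $\varepsilon_0/2$. Fixing its random choices shows that the repeated tester makes more than $n^{3-c}$ queries. $\square$

### 4.4 Proof of Lemma 4.3

We replace the $s_j$ one at a time. The other summands of $N$ add an independent vector to the outcomes, which cannot increase total variation distance. So it suffices to prove the bound $n^{-6}$ for $N=X+sU/\sqrt n$, where $U=uu^T-I$ and $u\sim\gamma$.

Let $\Pi_0$ be the orthogonal projection onto the span of the exact measurement matrices. Let $\mathcal A$ be the linear map given by the noisy ones, composed with $I-\Pi_0$. The outcomes are equivalent to $(\Pi_0N,\ \mathcal AN+\zeta)$.

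For a fixed symmetric $Y$, let $L_Y$ be the likelihood ratio of these outcomes under $N=X+Y$ against $N=X$. The two laws are Gaussian with the same covariance. Taking expectations under $N=X$ gives
$$\mathbb E[L_YL_{Y'}]=e^{\langle Y,\Pi Y'\rangle},\qquad \Pi=\Pi_0+\mathcal A^T(\mathcal A\mathcal A^T+I)^{-1}\mathcal A.$$
Here $0\preceq\Pi\preceq I$, and $\mathrm{tr}\,\Pi\le n^{2-c/2}$ by the bound on the cost.

The variable $\langle U,\Pi U\rangle$ is a sum of squares of quadratic polynomials in $u$, with mean $2\,\mathrm{tr}\,\Pi$. By hypercontractivity, the event $\mathcal U=\{\langle U,\Pi U\rangle\le n^{2-c/4}\}$ fails with negligible probability. On $\mathcal U$ we have $\|\Pi U\|_F\le n^{1-c/8}$.

Let $U'$ be an independent copy of $U$, and put $J=\langle U,\Pi U'\rangle/n$. For fixed $u\in\mathcal U$, the variable $J$ is a centered quadratic polynomial in $u'$ with $\|J\|_2\le\sqrt2\,n^{-c/8}$. Hence $\mathbb E[\mathbf 1_{\mathcal U}|J|^r]\le(2rn^{-c/8})^r$.

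Let $\delta_r$ be the difference between the $r$-th moments of $s$ in the two cases. It vanishes for $r\le\ell$, and $|\delta_r|\le2(\Lambda\ell)^r$. Therefore
$$\Big\|\mathbb E_u\mathbf 1_{\mathcal U}\big(\mathbb E_{\rm yes}L_{sU/\sqrt n}-\mathbb E_{\rm no}L_{sU/\sqrt n}\big)\Big\|_2^2=\sum_{r>\ell}\frac{\delta_r^2}{r!}\,\mathbb E[\mathbf 1_{\mathcal U}\mathbf 1_{\mathcal U'}J^r]\le\sum_{r>\ell}O(n^{-c/8})^r=O(n^{-15}).$$
The total variation distance is at most $\Pr[\mathcal U^c]+O(n^{-7})\le n^{-6}$. $\square$

### 4.5 Proof of Lemma 4.4

Queries $(x,z)$ with $|x|>2\sqrt n$ are always answered negatively. Let $\mathcal X$ be the set of $x$-parts of the other queries.

**Generating the cascade.** Working from the root down, we split scores as $\sigma_w=\sigma_w'+r_w$ and assign clusters $C_w\subseteq\mathcal X$. The root has cluster $\mathcal X$. A child $w$ of $v$ has cluster
$$C_w=\{x\in C_v:\sigma'_w(x)\ge-\Delta\}.$$
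A node is *active* if its cluster is nonempty. For an active node $w$, let $y_w$ be the first point of $C_w$.

At depth one, take $\sigma_i'=\sigma_i$. Now let $v$ be active at depth $k-1\ge1$, and let $\kappa=n^{-2\theta}$. Generate its children from a Poisson process $(G',g')$ as in Definition 3.1, with independent marks $(G'',g'')\sim N(0,I_{n+1})$. Put
$$\sigma'_w(x)=G'-\frac{\kappa^2}2+\sqrt{1-\kappa^2}\,\frac{g'\cdot(x-y_v)}{\rho_k}-\frac{|x-y_v|^2}{2\rho_k^2},\qquad r_w(x)=\kappa\Big(G''+\frac{g''\cdot(x-y_v)}{\rho_k}\Big).$$
Subtrees of inactive nodes are generated as in Definition 3.1.

The points $(G'+\kappa G''-\kappa^2/2,\ \sqrt{1-\kappa^2}\,g'+\kappa g'')$ again have intensity $e^{-G}dG\,\gamma(dg)$. So, by Lemma 3.2, the children's scores have the required law conditionally on all earlier levels. At any fixed $x$, the values $\sigma'_w(x)$ form an exponential process of weight $\exp(-\mathrm{Var}\,r_w(x)/2)\le1$.

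Let $\mathfrak F$ consist of the functions $\sigma'_w$ for all children of active nodes. It determines the clusters. Given $\mathfrak F$, the marks $(G'',g'')$ and the matrices $N_i$ are independent and have their original laws.

**Typical behavior.** With probability $1-o(1)$, the following hold before any deletion.

1. $\sum_w|C_w|\le qn^\theta$. Indeed, depth $k$ contributes at most $qe^{k\Delta}$ in expectation.
2. Each cluster at depth $k\geq 1$ has diameter at most $\rho_k\ln n$. This follows from Lemma 3.4.
3. For each $x\in\mathcal X$, the supremum over leaves defining $h(x)$ is attained at a leaf whose cluster contains $x$.
4. Every active depth-one node satisfies Lemma 4.1(a).

For item 3, apply Lemma 3.5 to the children of each $v$ with $x\in C_v$. At depth one the marks are $\phi_i(x)+V_i(x)$, and at depth $k\ge2$ they are $r_w(x)+V_w(x)/a_k$. Item 2 for $v$ gives $\mathrm{Var}\,r_w(x)\le\kappa^2(1+n^{2\theta}\ln^2n)=o(1)$. Together with Lemmas 3.3 and 4.1(b), this verifies the hypotheses.

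The union bounds in items 2–4 involve polynomially many events in expectation, each of negligible conditional probability. By items 3 and 4, the deletions in $\mathcal D_{\rm yes}$ do not change $h$ on $\mathcal X$.

**The measurements.** Fix an active depth-one node $i$ and write $N=N_i$. For an active node $w$ in its subtree, let $T_w$ be the tangent plane to $\phi_i$ at $y_w$. Thus
$$\phi_i(x)-T_w(x)=(x-y_w)^TN(x-y_w)/n.$$
Measure the $n$ coordinates of $Ny_i$ exactly. This determines $T_i$.

Next let $w$ be active at depth $k\ge2$, with parent $v$, and put $d=y_w-y_v$. Then
$$a_kr_w(x)+T_w(x)-T_v(x)=a_k\kappa\Big[\Big(G''-\frac{d^TNd}{na_k\kappa}\Big)+\Big(g''+\frac{2\rho_kNd}{na_k\kappa}\Big)\cdot\frac{x-y_v}{\rho_k}\Big]. \tag{2}$$
Measure the scalar in the first parenthesis. Measure also the coordinates of the vector in the second parenthesis, in an orthonormal basis of $\mathrm{span}\{x-y_v:x\in C_w\}$. These are at most $2|C_w|$ noisy measurements, with the noise supplied by $(G'',g'')$. They determine (2) on $C_w$.

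By item 2, $|d|\le\rho_kn^\theta\ln n$. So each of these measurements costs at most
$$\max\Big\{\frac{|d|^4}{n\rho_k^4\kappa^2},\ \frac{4|d|^2}{n\rho_k^2\kappa^2}\Big\}\le n^{9\theta-1}.$$
By item 1, there are at most $n^3$ active depth-one nodes, and the total cost for each is at most $n+2qn^{10\theta-1}\le n^{2-c/2}$.

**Recovering the answers.** Let $i=w_1,\dots,w_D$ be a path with $x\in C_{w_D}$. Its value in the supremum defining $h(x)$ is
$$\sigma_i(x)+T_i(x)+\sum_{k=2}^D\Big(a_k\sigma'_{w_k}(x)+\big[a_kr_{w_k}+T_{w_k}-T_{w_{k-1}}\big](x)\Big)+\big[\phi_i-T_{w_D}\big](x).$$
Everything except the last term is determined by $\mathfrak F$ and the measurements. The last term has magnitude $O(\rho_D^2\ln^2n/\sqrt n)\le n^{-6}$. By item 3, we can therefore compute $f(x)$ to within $n^{-6}$ for every $x\in\mathcal X$.

Before deletion, $f(x)$ has density at most $1$. So the probability that some query has $|z-f(x)|\le n^{-6}$ is at most $2qn^{-6}+o(1)=o(1)$. Otherwise the approximate values give all the answers. $\square$

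## 5 Non-Adaptive Upper Bound

The notation of Sections 3 and 4 is not used again.

### 5.1 Distance to Convexity from the Hessian

**Proposition 5.1.** *Let $\Omega$ be an open ball about the origin and let $\varphi\in C^2(\mathbb R^n)$. There is a convex $g:\Omega\to\mathbb R$ with*
$$\int_\Omega(\varphi-g)^2d\gamma\le2\int_\Omega\mathrm{neg}(\nabla^2\varphi)^2d\gamma.$$

Let $\pi$ be $\gamma$ conditioned on $\Omega$. We use two results from optimal transport. In both, $\nu$ is a probability measure with a positive density and finite second moment.

- *Brenier's theorem* [Vil03]. For each probability measure $\mu$ on $\Omega$, there is an a.e. unique gradient of a convex function that pushes $\nu$ to $\mu$.
- *Convexity along generalized geodesics* [AGS05, Section 9.3]. Let $T_0,T_1$ be two such gradients, and let $\mu_t$ be the image of $\nu$ under $(1-t)T_0+tT_1$. Then
$$\mathrm{KL}(\mu_t|\pi)\le(1-t)\mathrm{KL}(\mu_0|\pi)+t\,\mathrm{KL}(\mu_1|\pi)-\tfrac{t(1-t)}2\int|T_1-T_0|^2d\nu.$$

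If $\mu_0=\pi$, dividing by $t$ and letting $t\to0$ gives
$$\int|T_1-T_0|^2d\nu\le2\,\mathrm{KL}(\mu_1|\pi). \tag{3}$$

*Proof of Proposition 5.1.* Let $g$ be the projection of $\varphi$ onto the closed cone of convex functions in $L^2(\pi)$, and put $u=g-\varphi$. Then $\langle u,g\rangle=0$, and $\langle u,k\rangle\ge0$ for all convex $k\in L^2(\pi)$. Thus $\|u\|^2=-\langle u,\varphi\rangle$ and $\int u\,d\pi=0$. Also $u$ is bounded below, because $g$ has an affine minorant.

For small $\eta>0$, therefore, $\mu=(1+\eta u)\pi$ is a probability measure with $\mathrm{KL}(\mu|\pi)\le\eta^2\|u\|^2$. By monotone approximation with finite maxima of affine functions, $\int k\,d\mu\ge\int k\,d\pi$ for every proper lower semicontinuous convex $k$.

*Choosing a base measure.* Fix $\delta>0$, and let $R$ be the radius of $\Omega$. For a $2R$-Lipschitz function $w$ with $w(0)=0$, let $\nu_w$ have density proportional to $e^{-w(y)-\delta|y|^2/2}$. Let $\psi_0,\psi_1$ be the convex functions that vanish at $0$ and whose gradients push $\nu_w$ to $\pi$ and $\mu$ respectively. Both are $R$-Lipschitz.

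The map $w\mapsto\psi_1-\psi_0$ sends this convex set of functions, which is compact for locally uniform convergence, into itself. It is continuous. Indeed, gradients of locally uniformly convergent convex functions converge a.e., so uniqueness in Brenier's theorem identifies every subsequential limit. By the Schauder–Tychonoff theorem there is a fixed point.

Let $\nu$ be the corresponding measure and $\varrho$ its density. Put $T_i=\nabla\psi_i$ and $b=T_1-T_0$. Then
$$s:=-\nabla\ln\varrho=b+\delta y.$$

*Bounding $s$.* By (3), $\|b\|_{L^2(\nu)}\le\sqrt2\,\eta\|u\|$. Writing $\psi_1^*$ for the Legendre transform,
$$\int y\cdot T_1\,d\nu=\int\psi_1d\nu+\int\psi_1^*d\mu\ge\int\psi_1d\nu+\int\psi_1^*d\pi\ge\int y\cdot T_0\,d\nu.$$
Integration by parts gives $\int y\cdot s\,d\nu=n$. Hence $\delta\int|y|^2d\nu\le n$, so $\|\delta y\|_{L^2(\nu)}\le\sqrt{n\delta}$.

*Bounding $\nabla T_0$.* This step is Kolesnikov's argument [Kol10]. For a unit vector $e$, let $\nu_t$ be the translate of $\nu$ by $te$. Apply (3) to $T_0$ and $T_0(\cdot+te)$, and use data processing:
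$$\int|T_0(y+te)-T_0(y)|^2d\nu\le2\,\mathrm{KL}(\nu_t|\nu)=2\int_0^t\!\!\int e\cdot s(y)\,\big(\varrho(y-re)-\varrho(y)\big)\,dy\,dr.$$
By dominated convergence, the right side is $t^2\big(\int(e\cdot s)^2d\nu+o(1)\big)$ as $t\to0$. So $T_0$ has a weak derivative $\nabla T_0\succeq0$, and $\int\|\nabla T_0\|_F^2d\nu\le\int|s|^2d\nu$.

*Conclusion.* Put $\mathcal N=\|\mathrm{neg}(\nabla^2\varphi)\|_{L^2(\pi)}$, and let $M$ bound $|\nabla\varphi|$ and $\|\nabla^2\varphi\|_{\rm op}$ on $\Omega$. Integration by parts and Cauchy–Schwarz give
$$\int\nabla\varphi(T_0)\cdot s\,d\nu=\int\mathrm{tr}\big(\nabla^2\varphi(T_0)\nabla T_0\big)d\nu\ge-\mathcal N\|s\|_{L^2(\nu)}.$$
By Taylor's theorem,
$$\eta\|u\|^2=\int\big(\varphi(T_0)-\varphi(T_1)\big)d\nu\le\mathcal N\big(\sqrt2\,\eta\|u\|+\sqrt{n\delta}\big)+M\sqrt{n\delta}+M\eta^2\|u\|^2.$$
Let $\delta\to0$, divide by $\eta$, and let $\eta\to0$. This gives $\|u\|\le\sqrt2\,\mathcal N$. $\square$

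### 5.2 Setup

Assume $\varepsilon\le1/2$. It suffices to accept convex sets and reject $2\varepsilon$-far sets. Put $A=7/\varepsilon^2$.

**Lemma 5.2.** *Let $K$ be convex with $\gamma(K)\ge\varepsilon$, and let $p\sim N(0,I/4)$. Define*
$$h(x)=\inf\{\lambda>0:p+(x-p)/\lambda\in K\},\qquad f=(h-1)_+.$$
*With probability at least $\varepsilon^4/2$, the center $p$ is* good*, meaning:*

*(a) $p$ is interior to $K$, and $f$ is convex, $(2/\varepsilon)$-Lipschitz and zero on $K$;*

*(b) for $t\le1$, we have $\mathbb E\,P_tf(Z)\le A$ and $\mathbb E\,(P_tf-f)(Z)\le At/2$;*

*(c) for $a\le1$, we have $\gamma\{x\notin K:f(x)<a\}=O(a\sqrt n/\varepsilon^2)$.*

*Proof.* Let $m$ be the barycenter of $\gamma$ conditioned on $K$. Jensen's inequality gives $e^{v\cdot m}\le e^{|v|^2/2}/\varepsilon$ for all $v$, so $|m|^2\le2\ln(1/\varepsilon)$. Each one-dimensional marginal of the conditioned measure has density at most $1/(\sqrt{2\pi}\,\varepsilon)$. A nonnegative variable with this density bound has mean greater than $\varepsilon$. So every supporting hyperplane of $K$ is at distance greater than $\varepsilon$ from $m$, and $K$ contains the $\varepsilon$-ball about $m$.

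By Cauchy–Schwarz, $\gamma(K+m)\ge\gamma(K)^2e^{-|m|^2}\ge\varepsilon^4$. Thus, with probability at least $\varepsilon^4/2$, we have $p=(y+m)/2$ for some $y\in K$ and also $|p|\le\sqrt n/\varepsilon^2$. Then $K$ contains the $(\varepsilon/2)$-ball about $p$, which gives (a).

Since $h\le1$ on $K$, concentration gives $\mathbb Eh(Z)\le1+2/\varepsilon^2$. The gauge of $K-p$ is subadditive, and $2x-p=2(x-p)+(y-p)+m$. Hence $h(2x)\le2h(x)+1+2|m|/\varepsilon$. It follows that $\mathbb Ef(Z)$ and $\mathbb Ef(2Z)$ are at most $A$. Now (b) follows from $\mathbb EP_tf(Z)=\mathbb Ef(\sqrt{1+t}\,Z)$ and convexity along rays.

The measure in (c) is at most the total variation distance between $Z$ and $p+(Z-p)/(1+a)$. By Pinsker's inequality this is $O(a(|p|+\sqrt n))$. $\square$

Let $C_0$ be a large constant. Set
$$B=C_0\ln(n/\varepsilon),\qquad a_0=\frac{\varepsilon^4}{C_0\sqrt n},\qquad a_k=B^ka_0,\qquad b_k=\frac{a_k}{8B}.$$
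Let $D$ be least with $a_D\ge AB$, and set
$$\beta=\frac{\varepsilon}{C_0AB^3(D+1)^2},\qquad t_k=\beta a_k,\qquad \xi=\frac{\sqrt\varepsilon\,b_0}{10(D+1)}.$$
Then $Bt_D\le1$. The numbers $B$, $D$, $1/\beta$ and $1/(\xi\sqrt n)$ are all $\mathrm{poly}(\log n,1/\varepsilon)$. For any fixed $C$, taking $C_0$ large makes $e^{-B/C}$ smaller than any prescribed power of $\varepsilon/(C_0n)$.

For an arbitrary set $S$, a center $p$, and $0\le k\le D$, define
$$\varphi_k(x)=\int_0^{a_k}\mathbf 1\Big[p+\frac{x-p}{1+s}\notin S\Big]ds,\qquad F_k=P_{t_k}\varphi_k,\qquad \Phi_k=(k+1)F_k-b_k.$$
Put $\Phi=\max_k\Phi_k$ and $\Psi=\max_k\Phi_k/b_k$.

One query to $S$ yields a bit of mean $\varphi_k(x)/a_k$. By (1), $\|\nabla^2F_k\|_F\le2/\beta$ everywhere. If $S$ is convex and $p$ is good, then $\varphi_k=\min(f,a_k)$.

### 5.3 The Tester

We need a *curvature subroutine* with inputs $x$, $k$ and $\tau\in[\xi/2,2/\beta]$. Except with probability $e^{-B}$, it must raise an alarm if $\mathrm{neg}(\nabla^2F_k(x))>\tau$, and stay silent if $\mathrm{neg}(\nabla^2F_k(x))\le e^{-B/200}$.

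Here is a non-adaptive implementation. Let $Y$ be a bit of mean $\varphi_k(x+\sqrt{t_k}Z)/a_k$. By (1), $Y(ZZ^T-I)/\beta$ is an unbiased estimate of $\nabla^2F_k(x)$. Its mean squared Frobenius norm is at most $(n^2+n)/\beta^2$. So an average of $O(n^2/(\beta\tau)^2)$ copies has error at most $\tau/4$ with probability $8/9$. Take the median of $\mathrm{neg}$ over $O(B)$ such averages, and raise an alarm if it exceeds $\tau/2$.

The tester first estimates $\gamma(S)$ from $O(1/\varepsilon)$ samples and accepts if the estimate is below $3\varepsilon/2$. Otherwise it runs $O(\varepsilon^{-4})$ independent rounds and accepts if some round accepts.

A round draws $p\sim N(0,I/4)$. At each point $x$ sampled below, it computes estimates $\widehat\Phi_k$ within $b_k/100$ of $\Phi_k(x)$ for all $k$. With failure probability $e^{-B}$ this takes $\mathrm{poly}(\log n,1/\varepsilon)$ queries, and it gives an estimate $\widehat\Psi$ within $1/100$ of $\Psi(x)$. Level $k$ is *flagged* at $x$ if $k=D$ or $\widehat\Phi_k\ge\widehat\Phi_{k+1}-a_k/16$. The round accepts unless one of the following tests rejects.

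1. **Label test.** Sample $\lceil B/\varepsilon\rceil$ points $x\sim\gamma$. A point *matches* if $x\in S$ and $\widehat\Psi\le-1/3$, or if $x\notin S$ and $\widehat\Psi\ge1/3$. Reject if more than an $\varepsilon/2$ fraction of the points fail to match.
2. **Curvature test.** Let $\tau_j=2^{j-1}\xi$, and let $J$ be least with $\tau_J\ge2/\beta$. For each $0\le j<J$, sample $\lceil4^jJB\rceil$ points $x\sim\gamma$. At each, run the subroutine with $\tau=\tau_j$ for every $k$. Reject if a flagged level raises an alarm.

All queries can be chosen in advance. The subroutine makes $O(Bn^2/(\beta\tau_j)^2)$ queries per call, and $4^j/\tau_j^2=4/\xi^2$. Hence the total number of queries is
$$(n^2/\xi^2)\cdot\mathrm{poly}(\log n,1/\varepsilon)=n^3\cdot\mathrm{poly}(\log n,1/\varepsilon). \tag{4}$$

### 5.4 Proof of Theorem 2

Say that $x$ *agrees with margin $r$* if $x\in S$ and $\Psi(x)\le-r$, or if $x\notin S$ and $\Psi(x)\ge r$.

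**Lemma 5.3 (Completeness).** *Suppose $S$ is convex, $\gamma(S)\ge\varepsilon$, and $p$ is good.*

*(a) Points outside a set of measure $\varepsilon/5$ agree with margin $1/2$.*

*(b) For $x$ outside a set of measure $e^{-B}$, we have $\mathrm{neg}(\nabla^2F_k(x))\le e^{-B/200}$ whenever $k=D$ or $\Phi_k(x)\ge\Phi_{k+1}(x)-a_k/8$.*

**Lemma 5.4 (Soundness).** *Let $S$ and $p$ be arbitrary, and put $R(x)=\max\{\mathrm{neg}(\nabla^2F_k(x)):\Phi_k(x)=\Phi(x)\}$. Suppose $\mathbb ER(Z)^2\le\xi^2$, and points outside a set of measure $\varepsilon$ agree with margin $1/4$. Then $S$ is not $2\varepsilon$-far from convex.*

*Proof of Theorem 2.* Except with probability $e^{-\Omega(B)}$, all estimates and subroutine calls in all rounds are correct. In that case every level attaining $\Phi(x)$ is flagged, and every flagged level satisfies the condition in Lemma 5.3(b).

Suppose $S$ is convex. If $\gamma(S)<\varepsilon$, the first stage accepts with high probability. Otherwise, with high probability some round has a good center. By Lemma 5.3 and a Chernoff bound, that round accepts with probability $1-e^{-\Omega(B)}$.

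Suppose $S$ is $2\varepsilon$-far. Then $\gamma(S)\ge2\varepsilon$, so the first stage is unlikely to accept. For every center, one hypothesis of Lemma 5.4 fails. If the agreement hypothesis fails, the label test rejects with probability $1-e^{-\Omega(B)}$. Otherwise, since $R\le\tau_J$,
$$\xi^2<\mathbb ER^2\le\xi^2/4+\sum_{j<J}4^j\xi^2\Pr[R>\tau_j].$$
So $\Pr[R>\tau_j]\ge4^{-j}/(2J)$ for some $j$, and the curvature test rejects with probability $1-e^{-\Omega(B)}$. A union bound over the rounds completes the proof. $\square$

### 5.5 Proof of Lemma 5.3

(a) On $S$ we have $F_k\le P_{t_k}f-f$, and the right side is nonnegative everywhere. By Lemma 5.2(b) and Markov's inequality,
$$\gamma\{x\in S:\Psi(x)>-1/2\}\le\sum_k\frac{At_k}2\cdot\frac{2(k+1)}{b_k}\le8AB\beta(D+1)^2\le\frac\varepsilon{10}.$$
If $f(x)\ge a_0$, convexity shows that $f\ge a_0$ at one of the points $x\pm\sqrt{t_0}Z$. Then $F_0(x)\ge a_0/2$ and $\Psi(x)\ge4B-1$. By Lemma 5.2(c), the remaining points outside $S$ have measure at most $\varepsilon/10$.

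(b) We first show that $F_k\le F_{k+1}$ everywhere. Put $x_\pm=x\pm\sqrt{t_k}z$ and $x'_\pm=x\pm\sqrt{t_{k+1}}z$. We claim that
$$\varphi_k(x_+)+\varphi_k(x_-)\le\varphi_{k+1}(x'_+)+\varphi_{k+1}(x'_-).$$
If $f\ge a_{k+1}$ at either $x'_+$ or $x'_-$, the right side is at least $2a_k$, which bounds the left side. Otherwise the right side equals $f(x'_+)+f(x'_-)$, and convexity applies. Averaging over $z$ gives $F_k\le F_{k+1}$.

Next we show that the levels in (b) satisfy
$$\Pr\big[f(x+\sqrt{Bt_k}\,Z)\ge a_k\big]\le1/4. \tag{5}$$
For $k<D$, the hypothesis and $F_k\le F_{k+1}$ give $F_{k+1}(x)\le b_{k+1}+a_k/8=a_k/4$. Markov's inequality then gives (5). For $k=D$, the function $P_{Bt_D}f$ is $(2/\varepsilon)$-Lipschitz with mean at most $A$. So it is at most $AB/4\le a_D/4$ outside a set of measure $e^{-B}$, and (5) follows in the same way.

By (5), the convex set $E=\{z:f(x+\sqrt{Bt_k}\,z)<a_k\}$ has measure at least $3/4$. It contains the ball of radius $1/2$ about the origin, since otherwise it would lie in a halfspace of measure less than $3/4$. Hence $\sqrt B\,E$ contains the $\frac{\sqrt B-1}2$-neighborhood of $E$, and has measure at least $1-e^{-B/32}$.

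Consequently $Y=(f(x+\sqrt{t_k}Z)-a_k)_+$ is nonzero with probability at most $e^{-B/32}$. It is a $(2/\varepsilon)$-Lipschitz function of $Z$ with median zero, so $\|Y\|_2\le e^{-B/128}\|Y\|_4=O(e^{-B/128}/\varepsilon)$. Since $P_{t_k}f$ is convex, (1) gives
$$\mathrm{neg}(\nabla^2F_k(x))\le\|\nabla^2(P_{t_k}f-F_k)(x)\|_F\le\sqrt2\,\|Y\|_2/t_k\le e^{-B/200}.\qquad\square$$

### 5.6 Proof of Lemma 5.4

Choose a ball $\Omega$ of measure at least $1-\varepsilon/2$. The smooth functions $\Phi^\eta=\eta\ln\sum_ke^{\Phi_k/\eta}$ converge uniformly to $\Phi$ as $\eta\to0$. They satisfy $\nabla^2\Phi^\eta\succeq\sum_k\omega_k\nabla^2\Phi_k$, with probability weights $\omega_k\propto e^{\Phi_k/\eta}$.

Thus $\mathrm{neg}(\nabla^2\Phi^\eta)$ is uniformly bounded, and its upper limit is at most $(D+1)R$ at every point. By Proposition 5.1 and the reverse Fatou lemma, there is a convex $g$ with $\int_\Omega(\Phi-g)^2d\gamma\le3(D+1)^2\xi^2$. The part of $\Omega$ where $|\Phi-g|\ge b_0/4$ therefore has measure at most $0.48\varepsilon$.

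At a point that agrees with margin $1/4$, we have $\Phi\le-b_0/4$ if the point is in $S$, and $\Phi\ge b_0/4$ otherwise. So $S$ differs from the convex set $\{x\in\Omega:g(x)\le0\}$ on a set of measure at most $\varepsilon+\varepsilon/2+0.48\varepsilon<2\varepsilon$. $\square$

## 6 Adaptive Upper Bound

### 6.1 Proof of Theorem 3

We change only the curvature subroutine.

**Lemma 6.1.** *Fix $c\in(0,1)$. Let $M\ge n$ be sufficiently large in terms of $c$, and let $1/M\le\lambda\le2$. Let $\varphi:\mathbb R^n\to[0,1]$, and suppose a query at $z$ returns a fresh bit of mean $\varphi(z)$. Put $H=\mathbb E[\varphi(Z)(ZZ^T-I)]$. There is an adaptive procedure with $O_c(\sqrt n\,M^{2c}/\lambda^2)$ queries that raises an alarm*

- *with probability at least $1/20$ if $\lambda_{\min}(H)\le-\lambda$;*
- *with probability at most $1/100$ if $\lambda_{\min}(H)\ge-\lambda/M$.*

*Proof of Theorem 3.* Apply the lemma to $\varphi(z)=\varphi_k(x+\sqrt{t_k}z)/a_k$, for which $H=\beta\nabla^2F_k(x)$. Take $\lambda=\beta\tau/\sqrt n$ and $M=(C_0n/\varepsilon)^{C_1}$, where the absolute constant $C_1$ ensures $M\ge\max(n,1/\lambda)$. Take $C_0$ large in terms of $c$.

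If $\mathrm{neg}(\nabla^2F_k(x))>\tau$, then $\lambda_{\min}(H)\le-\lambda$. If $\mathrm{neg}(\nabla^2F_k(x))\le e^{-B/200}$, then $\lambda_{\min}(H)\ge-\lambda/M$. Run the procedure $O(B)$ times and raise an alarm if at least a $1/40$ fraction of the runs do.

This implements the subroutine with $O_c(Bn^{3/2}M^{2c}/(\beta\tau)^2)$ queries. The bound (4) becomes $n^{5/2}M^{2c}\,\mathrm{poly}(\log n,1/\varepsilon)$. Rescaling $c$ finishes the proof. $\square$

### 6.2 Proof of Lemma 6.1

Implied constants may depend on $c$.

**A gradient estimate.** Expanding $\varphi$ in Hermite polynomials gives
$$u(w):=\mathbb E\varphi(w+Z)=\mathbb E\big[\varphi(Z)e^{w\cdot Z-|w|^2/2}\big]=\sum_{k\ge0}\langle W_k,w^{\otimes k}\rangle.$$
Here the $W_k$ are symmetric tensors with $\sum_kk!\,\|W_k\|^2\le1$ and $2W_2=H$.

Let $r=\lceil400/c\rceil$. Choose $\alpha_0,\dots,\alpha_r$ with $\sum_j\alpha_jj^k=\mathbf 1[k=1]$ for $0\le k\le r$. Given $w$, draw $Z$, obtain bits $Y_j$ at the points $jw+Z$, and set $\widehat G(w)=(\sum_j\alpha_jY_j)Z$. Then
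$$\mathbb E\widehat G(w)=\sum_j\alpha_j\nabla u(jw)=Hw+b(w),\qquad b(w)=\sum_{k>r}\Big(\sum_j\alpha_jj^k\Big)(k+1)W_{k+1}[w^{\otimes k}].$$
Since $\widehat G(w)$ is a bounded scalar times $Z$, its centered version is $O(1)I$-subgaussian.

**The procedure.** Set
$$\sigma^2=\frac{M^{-c}}{\sqrt n},\qquad K=M^{c/4},\qquad\eta=\frac{\sigma^2\lambda}{4K^2\ln M},\qquad T=\Big\lceil\frac{2\ln M}{\eta\lambda}\Big\rceil.$$
Then $\eta^2T\le\sigma^2/K^2$, $\eta T\le4\ln M/\lambda$, and $T=O(\sqrt nM^{2c}/\lambda^2)$.

Draw $w_0\sim N(0,\sigma^2I)$ and iterate $w_{i+1}=w_i-\eta\widehat G(w_i)$. Run an independent copy, whose variables are denoted by primes. Raise an alarm if $|w_i\cdot w_i'|\ge K\sigma^2\sqrt n$ for some $i\le T$.

**The linear part.** Let $\Gamma=I-\eta H$. By (1), $\|H\|_{\rm op}\le2$, so the eigenvalues of $\Gamma$ lie in $[1/2,\sqrt2]$. Write $w_i=y_i+e_i$, where
$$y_i=\Gamma^iw_0+z_i,\qquad z_i=-\eta\sum_{j<i}\Gamma^{i-1-j}\zeta_j,\qquad e_i=-\eta\sum_{j<i}\Gamma^{i-1-j}b(w_j),$$
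and $\zeta_j$ is the centered version of $\widehat G(w_j)$ given the past.

Let $\Sigma_i=\max(I,\Gamma^{2i})$, with the maximum taken eigenvalue by eigenvalue, and let $s_i=\|\Sigma_i\|_F$. Successive conditioning shows that $z_i$ is $O(\sigma^2/K^2)\Sigma_i$-subgaussian and $y_i$ is $O(\sigma^2)\Sigma_i$-subgaussian.

Let $i^*$ be the first $i\le T$ with $s_i\ge K^2\sqrt n$, or $T$ if there is none. This index is deterministic. Since $s_{i+1}\le2s_i$, for $i\le i^*$ we have $\sigma^2s_i\le2M^{-c/2}$ and $\|\Gamma^i\|_{\rm op}\le M$. By Fact 2.1 and $\mathrm{tr}\,\Sigma_i\le\sqrt n\,s_i$, for such $i$ and all $p\ge2$,
$$\|y_i\cdot y_i'\|_p=O(p\sigma^2s_i)=O(pM^{-c/2}),\qquad\big\||y_i|\big\|_p=O(\sqrt p\,n^{1/4}). \tag{6}$$

**The nonlinear part.** Let $\mathcal E_j$ be the event that $|e_i|\le M^{-10}$ for all $i\le j$. For $j\le i^*$, (6) gives
$$\|\mathbf 1_{\mathcal E_j}\mathbf 1_{\mathcal E_j'}\,w_j\cdot w_j'\|_p=O(pM^{-c/2}).$$
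The second-moment matrix of the vector $\mathbf 1_{\mathcal E_j}w_j^{\otimes k}$ has Frobenius norm $\big(\mathbb E[\mathbf 1_{\mathcal E_j}\mathbf 1_{\mathcal E_j'}(w_j\cdot w_j')^{2k}]\big)^{1/2}$. This bounds its operator norm, so
$$\mathbb E\Big[\mathbf 1_{\mathcal E_j}\big|W_{k+1}[w_j^{\otimes k}]\big|^2\Big]\le\frac{O(kM^{-c/2})^k}{(k+1)!}\le O(M^{-c/2})^k.$$
Summing square roots over $k>r$ gives $\mathbb E[\mathbf 1_{\mathcal E_j}|b(w_j)|]=O(M^{-100})$.

If $\mathcal E_{i^*}$ fails, then considering the first failure shows that $\eta M\sum_{j<i^*}\mathbf 1_{\mathcal E_j}|b(w_j)|>M^{-10}$. By Markov's inequality this has probability $O(M^{-80})$. By (6) and $T\le M^{O(1)}$, we also have $|y_i|\le M$ for all $i\le i^*$ with probability $1-o(1)$. Hence, with probability $1-o(1)$ as $M\to\infty$,
$$|w_i\cdot w_i'-y_i\cdot y_i'|\le M^{-8}\qquad\text{for all }i\le i^*. \tag{7}$$
This error is much smaller than the alarm threshold $K\sigma^2\sqrt n=M^{-3c/4}$.

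**The two cases.** Suppose $\lambda_{\min}(H)\ge-\lambda/M$. Then $\Sigma_T\preceq2I$, so $s_i\le2\sqrt n$ throughout and $i^*=T$. By (6), each $|y_i\cdot y_i'|$ exceeds half the threshold with probability $e^{-\Omega(K)}$. A union bound and (7) show that the alarm has probability $o(1)$.

Suppose $\lambda_{\min}(H)\le-\lambda$. Then $\|\Gamma^{2T}\|_{\rm op}\ge e^{\eta\lambda T}\ge M^2$. So at $i=i^*$ we have $s_i\ge K^2\sqrt n$ and $\|\Gamma^{2i}\|_F\ge s_i-\sqrt n\ge s_i/2$.

The variable $w_0^T\Gamma^{2i}w_0'$ has variance $\sigma^4\|\Gamma^{2i}\|_F^2$, and its fourth moment is at most nine times its squared variance. By the Paley–Zygmund inequality, its absolute value is at least $\sigma^2s_i/4$ with probability at least $1/16$. By Fact 2.1, the other three terms of $y_i\cdot y_i'$ have $L^2$ norm $O(\sigma^2s_i/K)$. Using (7), with probability at least $1/20$ we get
$$|w_i\cdot w_i'|\ge\sigma^2s_i/5\ge K\sigma^2\sqrt n,$$
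and the alarm is raised. $\square$
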